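\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Aff}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\calO}{\mathcal O}
\newcommand{\calM}{\mathcal M}
\newcommand{\calX}{\mathcal X}
\newcommand{\calL}{\mathcal L}
\newcommand{\calC}{\mathcal C}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
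\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\DF}{DF}

\title{K-moduli of complete intersections of quadrics and cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the varieties on the boundary of the K-moduli space of complete intersections of any fixed number of quadrics and cubics, when the dimension is sufficiently large. Every K-semistable limit is a complete intersection of the same type. For intersections of cubics, it follows that K-stability coincides with GIT stability and that the K-moduli space is a GIT quotient of a Grassmannian. Both statements fail for hypersurfaces of every degree at least four.
\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the K-semistable degenerations of complete intersections of quadrics and cubics of large dimension. K-stability gives a projective moduli space for each family of Fano varieties, but the general theory does not say which varieties lie on its boundary. For complete intersections there are two basic questions. Is a K-semistable limit again a complete intersection? If the equations have the same degree, is the K-moduli space the GIT quotient of the space of equations?

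Positive answers have been obtained for cubic hypersurfaces and for intersections of two quadrics. In those cases the anticanonical volume is so large that it forces the limit of the hyperplane class to be Cartier. Once there are more equations, the volume is too small for this argument. Our first result answers the first question for any number of equations of degrees two and three, in large dimension.

\begin{theorem}\label{thm:main}
Fix integers $a,b\ge 0$ with $a+2b\ge 2$. There is an integer $n_0(a,b)$ with the following property. Let $X$ be a K-semistable $\Q$-Fano variety of dimension $n\ge n_0(a,b)$ that admits a $\Q$-Gorenstein smoothing to complete intersections of $a$ quadrics and $b$ cubics. Then $X$ is a complete intersection of $a$ quadrics and $b$ cubics in $\PP^{n+a+b}$.
\end{theorem}

The inequality $a+2b\ge2$ only excludes projective space and the quadric. As a consequence of the theorem, the K-semistable complete intersections of this type form a smooth connected component of the K-moduli stack (Proposition \ref{prop:component}). When the degrees are equal, we can name this component, which answers the second question.

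\begin{theorem}\label{thm:git}
Let $d=3$ and $c\ge1$, or let $d=2$ and $c\ge 2$. Let $n$ be sufficiently large in terms of $c$, and put $N=n+c+1$. A point of $\Gr(c,\Sym^d\C^N)$ is GIT semistable (resp.\ polystable, stable) if and only if it defines a complete intersection that is a K-semistable (resp.\ K-polystable, K-stable) $\Q$-Fano variety. The quotient
\[ \Gr(c,\Sym^d\C^N)/\!\!/\SL_N \]
is a connected component of the K-moduli space.
\end{theorem}

In particular, a GIT semistable system of $c$ cubics in sufficiently many variables cuts out an irreducible complete intersection with canonical singularities. The restriction on the degrees cannot be dropped; see Example \ref{ex:sharp}. The integer $n_0$ depends on the bounds of Ananyan and Hochster \cite{AH}. We do not make it explicit, and we prove nothing about limits of small dimension.

The proof works with the section ring of the limit of the hyperplane class, without knowing in advance that this class is Cartier. One step holds for every multidegree: any bounded number of independent linear forms is a regular sequence in this ring (Theorem \ref{thm:regular}).

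\subsection{Outline of the paper.}
In Section \ref{sec:limits}, we review earlier work, record the facts about K-stability that we use, and check that the moduli spaces in question are nonempty. Section \ref{sec:classification} contains the proof of Theorem \ref{thm:main}. In Section \ref{sec:moduli}, we describe the moduli space and prove Theorem \ref{thm:git}.

\section{K-semistable limits}\label{sec:limits}

All varieties are defined over $\C$. A $\Q$-Fano variety is a projective klt variety with ample anticanonical divisor. We follow \cite{KM} for singularities and \cite{Xu} for K-stability.

\subsection{Previous work}

Mabuchi and Mukai \cite{MM} compared K\"ahler--Einstein limits with GIT for quartic del Pezzo surfaces, and Odaka, Spotti, and Sun \cite{OSS} treated the remaining del Pezzo surfaces. Spotti and Sun \cite{SS} proved that K-moduli and GIT agree for intersections of two quadrics in all dimensions. For cubic hypersurfaces this was proved by Liu and Xu in dimension three \cite{LX} and by Liu in dimension four \cite{Liu}. By \cite{SS}, the case of cubic hypersurfaces of any dimension follows from the gap conjecture for the volume of an ordinary double point, a proof of which has recently appeared in the preprint \cite{ODP}. In higher degree other limits occur; see \cite{DLT} for K-polystable limits of hypersurfaces that lie on weighted projective degenerations of $\PP^n$.

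The higher dimensional results above come from comparing local and global volumes. For multidegree $(d_1,\dots,d_c)$, this bounds the volume density of a singularity from below by a number that tends to $\prod d_ie^{1-d_i}$ as $n\to\infty$. The limit is about $0.41$ for one cubic and $0.16$ for two, and it decays exponentially in $c$. We use different tools. Our volume estimates follow the pattern of Fujita's \cite{Fuj18}, but are made along fibers of rational maps. The small subalgebras of Ananyan and Hochster \cite{AH} reduce a variety of bounded degree to one of bounded dimension, as in the work of Erman, Sam, and Snowden on Hartshorne's conjecture \cite{ESS}. Finally, we use the semistability of the tangent sheaf, which H\"oring and Peternell \cite{HP} applied in another way to degenerations of $\PP^n$.

\subsection{Definitions}

Fix a multidegree $\bd=(d_1,\dots,d_c)$ with all $d_i\ge2$, and a dimension $n$. We write
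\[ N=n+c+1,\qquad D=\prod d_i,\qquad \kappa=\sum(d_i-1),\qquad r=n+1-\kappa .\]
A complete intersection of type $\bd$ in $\PP^{N-1}$ has degree $D$ and anticanonical sheaf $\calO(r)$. We assume that $r\ge1$.

\begin{definition}
A \emph{limit of type $\bd$} is a $\Q$-Fano variety $X$ that is the special fiber of a flat projective family $\calX\to T$ over a smooth pointed curve, such that $K_{\calX/T}$ is $\Q$-Cartier and the other fibers are smooth complete intersections of type $\bd$.
\end{definition}

The next lemma is standard; compare \cite{LX,Liu}.

\begin{lemma}\label{lem:ring}
Let $X$ be a limit of type $\bd$ and dimension $n\ge3$. There is an ample $\Q$-Cartier Weil divisor $L$ with $-K_X\sim rL$ such that $R=\bigoplus_{m\ge0}H^0(X,mL)$ is a Cohen--Macaulay domain with Hilbert series
\begin{equation}\label{eq:hilb}
H_R(t)=\frac{\prod(1-t^{d_i})}{(1-t)^N}.
\end{equation}
\end{lemma}

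\begin{proof}
After a finite base change and shrinking $T$, the hyperplane class extends to a Weil divisor $\calL$ on $\calX$. The special fiber is integral, so we may assume that $r\calL\sim-K_{\calX/T}$. By inversion of adjunction $\calX$ is klt, hence the sheaves $\calO_\calX(m\calL)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}. They therefore restrict to $\calO_X(mL)$, where $L=\calL|_X$. Kawamata--Viehweg vanishing gives $H^i(X,mL)=0$ for $i>0$ and $m\ge0$, and \eqref{eq:hilb} follows by flatness. Together with Serre duality, it also gives $H^i(X,mL)=0$ for $i<n$ and $m<0$. Thus $R$ is Cohen--Macaulay.
\end{proof}

Let $v$ be a divisorial valuation on $X$, with log discrepancy $A_X(v)$. For $0\ne f\in R_m$, let $v(f)$ be the value of $v$ on the $\Q$-Cartier divisor of $f$. Put
\[ S(v)=\frac1D\int_0^\infty\vol(L-tv)\,dt=\lim_m\ \max_{\{f_i\}}\frac{\sum v(f_i)}{m\dim R_m}, \]
where $m$ is sufficiently divisible and $\{f_i\}$ runs over the bases of $R_m$ \cite{BJ}. We will use the following results.

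\begin{enumerate}[(K1)]
\item $X$ is K-semistable if and only if $A_X(v)\ge rS(v)$ for all $v$, and the analogous criterion holds for log Fano pairs \cite{Fuj19,Li}.
\item Suppose that $X$ is K-semistable. Consider a finitely generated decreasing $\mathbb Z$-filtration of $R$, and let $w_m=\sum_\lambda\lambda\dim\operatorname{gr}^\lambda R_m$. Write $w_m/(m\dim R_m)=F_0+F_1m^{-1}+O(m^{-2})$ for divisible $m$. Then the Donaldson--Futaki invariant $\DF=-2F_1$ of the associated test configuration is nonnegative \cite{BHJ}.
\item If $X$ is K-polystable, then it has a K\"ahler--Einstein metric \cite{LXZ}, and so $T_X$ is slope semistable with respect to $-K_X$ \cite[Theorem A]{DGP}.
\item K-semistability is open in $\Q$-Gorenstein families of log Fano pairs. The K-semistable $\Q$-Fano varieties of given dimension and volume form an Artin stack of finite type with a projective good moduli space. Its closed points are the K-polystable varieties, and each of its points degenerates isotrivially to a closed point. See \cite{LXZ,Xu} and the references there.
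\end{enumerate}

\subsection{K-semistable complete intersections exist}

The next proposition combines two known constructions, cyclic covers (compare \cite{AGP}) and degeneration to a cone. We include the proof because Section \ref{sec:moduli} needs the statement.

\begin{proposition}\label{prop:exist}
A general Fano complete intersection of type $\bd$ is K-semistable.
\end{proposition}

\begin{proof}
We use induction on $c+n$, the case $c=0$ being $\PP^n$. Put $d=d_c$ and choose general forms $F_1,\dots,F_c$ in $N-1$ variables. Let $Y=V(F_1,\dots,F_{c-1})$, which has dimension $n$, and let $W=Y\cap V(F_c)$. By induction $Y$ is K-semistable, and so is $W$ if $r\ge2$. Set
\[ \gamma=1-\frac{r-1}{dn}\ \ge\ 1-\frac1d. \]
If $r=1$, then $(Y,\gamma W)$ is a log canonical Calabi--Yau pair. If $r\ge2$, the equations $F_1=\dots=F_{c-1}=F_c-tz=0$ in $\PP(1^{N-1},d)$ degenerate $Y$ to the projective cone over $(W,\calO(d))$, with $W=(z=0)$ as the divisor at infinity. This cone with boundary $\gamma W$ is K-semistable \cite[Proposition 2.11]{LZ}, so $(Y,\gamma W)$ is K-semistable by (K4).

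The inequality in (K1) is affine linear in the coefficient of $W$. In both cases it follows that $(Y,(1-\frac1d)W)$ is K-semistable. K-semistability is preserved by crepant finite Galois covers \cite{LZhu,Zhuang}. Hence the cyclic cover $z^d=F_c$ of $Y$ is K-semistable. It is a smooth complete intersection of type $\bd$, and we conclude by (K4).
\end{proof}

\section{Classification}\label{sec:classification}

In this section $X$ is a K-semistable limit of type $\bd$, and $L$ and $R$ are as in Lemma \ref{lem:ring}. A quantity is called \emph{bounded} if it has an upper bound depending only on $\bd$. We always assume that $n\ge3$ and $r\ge n/2$.

Here is the plan. We first show that subrings of $R$ have bounded degree and that linear forms give regular sequences. It follows that the quadric and cubic relations of $R$ have large strength. If there were any further relation among the generators of degree at most two, these equations would produce a differential form that destabilizes $T_X$. Thus $R$ is a weighted complete intersection, and a test configuration rules out generators of degree two.

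\subsection{Degrees of subrings}

Let $B\subset R$ be a finitely generated graded subalgebra of dimension $q+1\ge2$ with $B_1\ne0$. Its \emph{degree} is $\deg B=\lim q!\dim B_m/m^q$. The limit exists because $\dim B_m$ is nondecreasing and eventually a quasi-polynomial.

\begin{lemma}\label{lem:degree}
We have $\deg B\le\left(\frac{n+1}{r}\right)^q\le e^{2\kappa}$.
\end{lemma}

\begin{proof}
The second inequality holds because $(n+1)/r=1+\kappa/r$ and $q\le n\le 2r$.

Fix $0\ne x\in B_1$ and a general point of $X$. Choose local coordinates $y_1,\dots,y_n$ there, the first $q$ of which are pulled back from local coordinates on $\Proj B$. Let $v$ be the order of vanishing along $y_1=\dots=y_q=0$, so that $A_X(v)=q$. Write exponents as $\alpha=(\alpha',\alpha'')\in\RR^q\times\RR^{n-q}$, put $|\alpha'|=\alpha_1+\dots+\alpha_q$, and order the exponents lexicographically by $(|\alpha'|,\alpha_2,\dots,\alpha_n)$. For $0\ne f\in R_m$, let $\nu(f)$ be the smallest exponent in the expansion of $f/x^m$.

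Let $\calC\subset\RR_{\ge0}\times\RR_{\ge0}^n$ be the closed convex cone generated by the points $(m,\nu(f))$, and denote its first coordinate by $t$. Up to a unimodular change of coordinates, the slice $t=1$ is the Okounkov body of $L$ for a flag starting with the divisor that defines $v$. Thus $S(v)$ is the average of $|\alpha'|$ on this slice \cite{LM,BJ}. By homogeneity,
\begin{equation}\label{eq:average}
(n+1)S(v)=\frac{\int_\calC|\alpha'|e^{-t}}{\int_\calC e^{-t}}.
\end{equation}

For $f\in B_m$, the expansion of $f/x^m$ involves only $y_1,\dots,y_q$. Let $\Delta\subset\RR^q$ be the closed convex hull of the points $\nu(f)/m$ with $0\neq f\in B_m$ and $m\ge1$. Since $\nu$ takes $\dim B_m$ values on $B_m\setminus0$, counting lattice points gives
\[ q!\vol\Delta\ge\varepsilon^q,\qquad\text{where }\varepsilon=(\deg B)^{1/q}. \]

Now fix $\alpha''$ in the projection of $\calC$. Let $\calC_t=\{\alpha':(t,\alpha',\alpha'')\in\calC\}$, and let $t_0$ be the infimum of the $t$ for which this set is nonempty. For $t>t_0$ put $g(t)=(q!\vol\calC_t)^{1/q}$. Because $\calC$ is a convex cone, $\calC_{t+h}\supset\calC_t+h\Delta$ for $h\ge0$. The Brunn--Minkowski inequality gives $g(t+h)\ge g(t)+h\varepsilon$. Therefore $g(t)^{q+1}\ge(q+1)\varepsilon\int_{t_0}^tg^q$, and so
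\[ \int_{t_0}^\infty g^{q+1}e^{-t}\,dt\ge(q+1)\varepsilon\int_{t_0}^\infty g^qe^{-t}\,dt. \]
Among subsets of $\RR^q_{\ge0}$ with the same volume as $\calC_t$, the simplex $|\alpha'|\le g(t)$ minimizes the integral of $|\alpha'|$. Hence
\[ \int_{t_0}^\infty e^{-t}\int_{\calC_t}|\alpha'|\,d\alpha'\,dt\ \ge\ \frac{q}{(q+1)!}\int_{t_0}^\infty g^{q+1}e^{-t}\,dt\ \ge\ q\varepsilon\int_{t_0}^\infty e^{-t}\vol\calC_t\,dt. \]
Integrating over $\alpha''$ and using \eqref{eq:average}, we find that $(n+1)S(v)\ge q\varepsilon$. By (K1) we have $q\ge rS(v)$, so $\varepsilon\le(n+1)/r$.
\end{proof}

\subsection{Linear forms}

\begin{theorem}\label{thm:regular}
Fix $\bd$ and an integer $\sigma\ge1$. If $n$ is sufficiently large, then every linearly independent sequence of at most $\sigma$ elements of $R_1$ is a regular sequence in $R$.
\end{theorem}

\begin{proof}
Since $R$ is Cohen--Macaulay, it suffices to show that $k$ independent elements generate an ideal of height $k$ for each $k\le\sigma$. This is clear for $k=1$. Assume it for some $k<\sigma$, and suppose that the independent elements $x_0,\dots,x_k\in R_1$ generate an ideal of height only $k$.

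\medskip\noindent\textbf{Step 1: The map $[x_0:\dots:x_k]\colon X\dashrightarrow\PP^k$ is dominant.}
Otherwise its image is a nondegenerate proper subvariety, and so has degree at least $2$. This contradicts Lemma \ref{lem:degree} once $(1+\kappa/r)^k<2$.

After a linear change of coordinates, we may assume that $[1:0:\dots:0]$ is a general point of $\PP^k$. Let $\pi\colon X'\to X$ be a resolution on which the map becomes a morphism. Let $\Phi'$ be a component of the fiber over this point, and put $\Phi=\pi(\Phi')$ and $\gamma=L^{n-k}\cdot\Phi$. The prime ideal $\mathfrak p\subset R$ of $\Phi$ contains $x_1,\dots,x_k$ but not $x_0$.

\medskip\noindent\textbf{Step 2: We have $\gamma/D\ge(2k+2)^{-k}$.}
The variety $\Phi'$ is smooth with trivial normal bundle, and $\pi$ is an isomorphism at its generic point. Let $v$ be the order of vanishing along $\Phi'$, so that $A_X(v)=k$. For divisible $m$, vanishing to order $j$ along $\Phi'$ imposes at most $\binom{j+k-1}{k}h^0(\Phi',m\pi^*L)$ conditions on $R_m$. Therefore
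\[ \vol(L-tv)\ge D-\binom nk\gamma t^k. \]
If $\tau$ is the positive root of the right side, then $S(v)\ge\frac{k}{k+1}\tau$. By (K1), $\tau\le(k+1)/r$. Hence
\[ \frac\gamma D=\frac{1}{\binom nk\tau^k}\ge\left(\frac{r}{n(k+1)}\right)^k\ge(2k+2)^{-k}. \]

\medskip\noindent\textbf{Step 3: There is a divisorial valuation $w$ with $A_X(w)\le k$ and $w(x_i)\ge1$ for $0\le i\le k$.}
The common zero locus of $x_0,\dots,x_k$ in $X$ has a component of codimension $k$. Near its generic point, pass to the index one cover of $L$. The cover is klt, and the $x_i$ become functions on it. On a klt variety, an ideal whose zero locus has a component of codimension $k$ has log canonical threshold at most $k$. This is \cite[Theorem 18.22]{K+}, applied to general elements of the ideal after cutting down to dimension $k$. A divisor computing the threshold gives, after rescaling, a valuation with the required properties on the cover. The cover is \'etale in codimension one, so the restriction $w$ of this valuation to $X$ has the same log discrepancy \cite[proof of Proposition 5.20]{KM}.

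\medskip\noindent\textbf{Step 4: We have $(n+1)S(w)\ge k+\gamma/D$.}
By induction $x_1,\dots,x_k$ is a regular sequence. Put $\bar R=R/(x_1,\dots,x_k)$. For each $l$, choose a basis of $\bar R_l$ adapted to the subspaces $x_0^i\bar R_{l-i}$. Lift each basis element to a multiple of $x_0^i$ in $R_l$, with $i$ as large as possible. Multiplication by $x_0$ is injective on $R/\mathfrak p$, so the sum of the values of $w$ on these lifts is at least
\[ \sum_{i\ge1}\dim x_0^i\bar R_{l-i}\ \ge\ \sum_{i\ge1}\dim(R/\mathfrak p)_{l-i}. \]
The products of all the lifts with the monomials in $x_1,\dots,x_k$ form a basis of $R$. The sum of the values of $w$ on its members of degree $m$ is at least the coefficient of $t^m$ in
\[ \frac{kt}{1-t}H_R(t)+\frac{t}{(1-t)^{k+1}}H_{R/\mathfrak p}(t). \]
This coefficient is asymptotic to $(kD+\gamma)m^{n+1}/(n+1)!$, while $m\dim R_m$ is asymptotic to $Dm^{n+1}/n!$. This proves the claim.

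\medskip
Applying (K1) to $w$ gives $(n+1)k\ge r(k+\gamma/D)$, that is, $k\kappa\ge r\gamma/D$. By Step 2, $r\le k\kappa(2k+2)^k$, which is false for large $n$.
\end{proof}

\subsection{Forms of large strength}

We next collect the commutative algebra that we need. In this subsection, all forms have positive degree and belong to a standard graded polynomial ring, in any number of variables.

\begin{definition}
A list of forms $f_1,\dots,f_m$ has \emph{strength greater than $\sigma$} if no nontrivial linear combination of members of the same degree can be written as $\sum_{i=1}^\sigma g_ih_i$, with $g_i$ and $h_i$ forms of positive degree or zero. The list is \emph{good} if it is a regular sequence and its zero scheme is regular in codimension $\sum\deg f_i$.
\end{definition}

\begin{theorem}[{\cite[Theorem A]{AH}}]\label{thm:AH}
There is a function $\alpha(m,d)$, independent of the number of variables, such that every list of at most $m$ forms of degree at most $d$ and strength greater than $\alpha(m,d)$ is good.
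\end{theorem}

The following is the construction of small subalgebras from \cite{AH}, arranged so that a given list of large strength is left untouched.

\begin{lemma}\label{lem:small}
There is a function $\beta(m,d)$ with the following property. Let $F$ and $G$ be lists with at most $m$ forms in total, all of degree at most $d$. If $F$ has strength greater than $\beta(m,d)$, then there is a list of forms $u$ such that $(F,u)$ is good and $G\subset\C[F,u]$.
\end{lemma}

\begin{proof}
Start with $u=G$. Let $m'$ be the length of $(F,u)$. If this list is not good, then a nontrivial homogeneous linear combination of its members is a sum of $\alpha(m',d)$ products. Provided that $F$ has strength greater than $\alpha(m',d)$, this combination involves a member of $u$. Replace that member by the nonzero factors of the products, and repeat. The inclusion $G\subset\C[F,u]$ is preserved.

Each step replaces one form by at most $2\alpha(m',d)$ forms of lower degree. Thus the tree of possible successive lists of degrees is finitely branching and has no infinite path. It is therefore finite, and we take $\beta(m,d)$ to be the largest value of $\alpha(m',d)$ that occurs in it.
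\end{proof}

\begin{lemma}\label{lem:rational}
Let $f\colon\Aff^N\to\Aff^m$ be given by a good list. Then $f$ is flat, and $\Aff^N\times_{\Aff^m}Y$ has rational singularities for every morphism $Y\to\Aff^m$ from a smooth variety.
\end{lemma}

\begin{proof}
A homogeneous regular sequence defines a flat morphism. Put $\eta=\sum\deg f_i$. If $f^{-1}(0)$ is singular, cut it by general hyperplanes through the origin until it has dimension $\eta+1$. The result is the cone over a smooth Fano complete intersection, so it has rational singularities.

We now apply the results of Elkik \cite[Th\'eor\`emes 2, 4, 5]{Elk}. A scheme has rational singularities along a Cartier divisor that has them, so $f^{-1}(0)$ has a rational singularity at the origin. The locus where the fibers of $f$ have rational singularities is open. It is invariant under scaling and contains the origin, so it is all of $\Aff^N$. Finally, a flat family with such fibers over a smooth base has rational singularities.
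\end{proof}

\subsection{Quadrics and cubics}

From now on, $\bd$ consists of $a$ twos and $b$ threes, and $\kappa=a+2b\ge2$.

Let $P_0=\Sym R_1=\C[x_1,\dots,x_N]$, and let $I$ be the kernel of $P_0\to R$. By Lemma \ref{lem:degree}, $I$ defines a nondegenerate projective variety of bounded degree. Its codimension $h_0$ is less than its degree, and Castelnuovo's bound gives $\dim I_2\le\binom{h_0+1}{2}$. By \eqref{eq:hilb},
\[ \dim I_2=a+s,\qquad\text{where } s=\dim\operatorname{coker}\big((P_0)_2\to R_2\big). \]
Thus $h_0$ and $s$ are bounded.

Let $P=P_0[\mu_1,\dots,\mu_s]$, with $\deg\mu_j=2$. Extend the map to $P\to R$ by sending the $\mu_j$ to lifts of a basis of this cokernel, and let $J$ be the kernel. Then $J$ is prime, $J_1=0$, and $J_2=I_2$. By \eqref{eq:hilb},
\[ \dim J_3\ge\dim P_3-\dim R_3=(a+s)N+b. \]
We may therefore choose a basis $Q=(Q_1,\dots,Q_{a+s})$ of $J_2$, and elements $C=(C_1,\dots,C_b)$ of $J_3$ that are linearly independent modulo $P_1J_2$. Write
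\[ C_i=C_i^0+\sum_{j=1}^s\ell_{ij}\mu_j, \]
where $C^0_i\in P_0$ is a cubic and the $\ell_{ij}\in P_0$ are linear.

\begin{lemma}\label{lem:strength}
For every $\sigma$, the list $(Q,C^0)$ has strength greater than $\sigma$ when $n$ is sufficiently large.
\end{lemma}

\begin{proof}
In a product of degree two or three, one factor is linear. So if the statement fails, some nontrivial linear combination $F$ of the $Q_i$, or of the $C_i$, can be written in $P$ as
\[ F=\sum_{i=1}^k\ell_ig_i, \]
where $k\le\sigma+s$ and the $\ell_i$ are independent linear forms. By Theorem \ref{thm:regular}, the $\ell_i$ form a regular sequence in $R$. Since $F$ vanishes in $R$, we have $g_i=\sum_jy_{ij}\ell_j$ in $R$ for a skew-symmetric matrix $(y_{ij})$. Its entries have degree $\deg F-2\le1$, so we may regard them as elements of $P$. Then
\[ F=\sum_i\ell_i\Big(g_i-\sum_jy_{ij}\ell_j\Big)\in P_1\cdot J_{\deg F-1}, \]
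contrary to the choice of $Q$ and $C$.
\end{proof}

The first sentence of this proof is where the restriction on the degrees is essential. We can now show that $Q$ and $C$ generate all the relations.

\begin{proposition}\label{prop:wci}
If $X$ is K-polystable and $n$ is sufficiently large, then $(Q,C)$ is a regular sequence and $R=P/(Q,C)$.
\end{proposition}

\begin{proof}
Let $Z=\Spec P/J\subset\Aff^{N+s}$ and $p=\dim Z$. Then $2\le p\le n+1$, and the codimension $h=N+s-p\le h_0+s$ is bounded.

\medskip\noindent\textbf{Step 1: Reduction to a bounded number of variables.}
Choose a transcendence basis of $\C(Z)$ among the coordinates $x_i,\mu_j$, containing $x_1$. Each of the other $h$ coordinates satisfies an irreducible weighted homogeneous equation over this basis. Call these equations $G_1,\dots,G_h$. The subring of $R$ generated by the basis and the $i$-th remaining coordinate is a weighted hypersurface ring of degree at least $2^{-s}\deg G_i$. By Lemma \ref{lem:degree}, the degrees of the $G_i$ are bounded. Their Jacobian matrix has rank $h$ at the generic point of $Z$, so $Z$ is an irreducible component of $V(G_1,\dots,G_h)$.

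View the $G_i$ as polynomials in $\mu$ over $P_0$. Their nonconstant coefficients, together with the nonzero $\ell_{ij}$, are a bounded number of forms of bounded degree. By Lemmas \ref{lem:strength} and \ref{lem:small}, for large $n$ they all lie in $\C[Q,C^0,u]$ for some good list $(Q,C^0,u)$. Consider
\[ \theta=(\theta_1,\dots,\theta_M)=(Q,C,u,\mu)\colon\Aff^{N+s}\to\Aff^M. \]
The $\ell_{ij}$ are combinations of the linear members of $u$. So $\theta$ differs from $(Q,C^0,u)\times\mathrm{id}_{\Aff^s}$ by an automorphism of $\Aff^M$, and the conclusions of Lemma \ref{lem:rational} hold for $\theta$.

Let $Y$ be the closure of $\theta(Z)$, and put $k=\dim Y$. Each $G_i$ is the pullback of a function vanishing on $Y$. Hence $Z\subset\theta^{-1}(Y)\subset V(G_1,\dots,G_h)$, and $Z$ is a component of $\theta^{-1}(Y)$. By flatness,
\[ p=k+N+s-M. \]

\medskip\noindent\textbf{Step 2: A differential form of small degree.}
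Choose $k$ of the coordinates $\theta_i$ that form a transcendence basis of $\C(Y)$, and let $\Sigma$ be the set of their indices. None of them belongs to $Q$ or $C$, since these vanish on $Y$. The relative dualizing sheaf of $\theta$ is generated by
\[ \eta=\frac{dx_1\wedge\dots\wedge dx_N\wedge d\mu_1\wedge\dots\wedge d\mu_s}{d\theta_1\wedge\dots\wedge d\theta_M}. \]
Let $Y'\to Y$ be a resolution. By Lemma \ref{lem:rational}, $\Aff^{N+s}\times_{\Aff^M}Y'$ has rational singularities. One of its connected components $Z'$ maps properly and birationally to $Z$. The form
\[ \omega=\Big(\bigwedge_{i\in\Sigma}d\theta_i\Big)\wedge\eta \]
is a nonzero section of $\omega_{Z'}=\omega_{Y'}|_{Z'}\otimes\omega_{Z'/Y'}$. Since $Z'$ has rational singularities, $\omega$ is a regular $p$-form on a resolution $Z''$ of $Z'$.

As a rational form on $Z$, it is homogeneous of degree $j=N+2s-\sum_{i\notin\Sigma}\deg\theta_i$. There are $M-k$ indices outside $\Sigma$, and they include those of $Q$ and $C$. Therefore
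\begin{equation}\label{eq:coindex}
p-j=-s+\sum_{i\notin\Sigma}(\deg\theta_i-1)\ \ge\ -s+(a+s)+2b=\kappa.
\end{equation}

\medskip\noindent\textbf{Step 3: We have $p=n+1$.}
Let $\widehat X\subset\Spec R$ be the $\mathbb G_m$-torsor over the smooth locus $X_{\mathrm{reg}}$ defined by $L$. The morphism $\widehat X\to Z$ is dominant. Because $Z''\to Z$ is proper, this morphism lifts to $Z''$ outside a subset of codimension two. So $\omega$ pulls back to a regular form on the smooth variety $\widehat X$.

The contraction of $\omega$ with the Euler vector field is nonzero on $Z$, because $\omega$ is a form of top degree. Its pullback to $\widehat X$ is therefore nonzero, and defines a section of $\Omega^{p-1}_{X_{\mathrm{reg}}}\otimes\calO(jL)$. We obtain an injection $\calO_X(-jL)\to\Omega_X^{[p-1]}$. By (K3), $T_X$ is semistable, and hence so is $\Omega_X^{[p-1]}$. Comparing slopes gives $j\ge(p-1)r/n$. Combined with \eqref{eq:coindex}, this yields
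\[ (p-1)-(\kappa-1)\ \ge\ j\ \ge\ (p-1)\Big(1-\frac{\kappa-1}{n}\Big). \]
As $\kappa\ge2$, we conclude that $p-1\ge n$.

\medskip
The scheme $V(Q,C)$ is the preimage under $\theta$ of a linear subspace. It is therefore a normal complete intersection of dimension $N+s-(a+s+b)=n+1$. Being a cone, it is connected, hence integral. It contains $Z$, which has the same dimension, so $J=(Q,C)$. The Hilbert series of $P/J$ is then equal to \eqref{eq:hilb}, and the inclusion $P/J\subset R$ is an equality.
\end{proof}

It remains to remove the generators of degree two.

\begin{proposition}\label{prop:s=0}
If $X$ is K-polystable and $n$ is sufficiently large, then $s=0$.
\end{proposition}

\begin{proof}
Choose coordinates such that the $\ell_{ij}$ span $\langle x_1,\dots,x_l\rangle$, where $l\le bs$. Give weight $3$ to $x_1,\dots,x_l$, weight $1$ to the other $x_i$, and weight $0$ to the $\mu_j$. Filter $R$ by letting $\mathcal F^\lambda R$ be the span of the monomials of weight at least $\lambda$.

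Let a bar denote setting $x_1=\dots=x_l=0$. This lowers strength by at most $l$, so for large $n$ the list $(\bar Q,\bar C^0)$ is a regular sequence, by Lemma \ref{lem:strength} and Theorem \ref{thm:AH}. The parts of lowest weight of the equations of $R$ are thus
\[ \bar Q_i\quad\text{(of weight $2$)},\qquad \bar C_i^0+\sum_j\ell_{ij}\mu_j\quad\text{(of weight $3$)}. \]
They form a regular sequence in $P$, since they do so modulo $\mu$. Hence they generate the initial ideal of $J$, and $\operatorname{gr}R$ is the bigraded complete intersection that they define. Differentiating its bigraded Hilbert series, we get
\[ \sum_mw_mt^m=H_R(t)\left(\frac{(N+2l)t}{1-t}-\frac{2(a+s)t^2}{1-t^2}-\frac{3bt^3}{1-t^3}\right). \]
The poles away from $t=1$ are at most simple, so they contribute $O(1)$ to $w_m$. Put $t=e^{-z}$. Then $H_R=Dz^{-n-1}(1+\frac r2z+O(z^2))$, and the second factor is $\phi/z-\psi/2+O(z)$, where
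\begin{align*}
\phi&=N+2l-(a+s)-b=n+1+2l-s,\\
\psi&=N+2l-2(a+s)-3b=r+2l-2s.
\end{align*}
It follows that
\[ \frac{\dim R_m}{D}=\frac{m^n}{n!}+\frac r2\cdot\frac{m^{n-1}}{(n-1)!}+\cdots,\qquad
\frac{w_m}{D}=\phi\,\frac{m^{n+1}}{(n+1)!}+\frac{r\phi-\psi}{2}\cdot\frac{m^n}{n!}+\cdots. \]
Therefore
\[ \DF=\psi-\frac{r\phi}{n+1}=\frac{2l\kappa}{n+1}-s\Big(1+\frac{\kappa}{n+1}\Big)\le s\Big(\frac{2b\kappa}{n+1}-1\Big). \]
When $n+1>2b\kappa$, (K2) forces $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ is K-polystable, Propositions \ref{prop:wci} and \ref{prop:s=0} show that $X=\Proj R$ is a complete intersection of $a$ quadrics and $b$ cubics. All the lower bounds imposed on $n$ depend only on $a$ and $b$.

In general, $X$ degenerates isotrivially to a K-polystable variety $X_0$. By (K4), $X$ lies in the closure of the locus of smooth complete intersections in the K-moduli stack, and hence so does $X_0$. Thus $X_0$ is a limit of type $\bd$, and so it is a complete intersection. We have $H^2(X_0,\calO)=0$ and $H^1(X_0,\calO(m))=0$ for all $m$. Consequently the line bundle $\calO(1)$, its sections, and the equations of $X_0$ all lift to any small deformation of $X_0$. In particular, $X$ is a complete intersection of the same type.
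\end{proof}

\section{The moduli space}\label{sec:moduli}

Let $U_\bd$ be the open subset of the Hilbert scheme of $\PP^{N-1}$ that parameterizes K-semistable $\Q$-Fano complete intersections of type $\bd$. It is smooth and irreducible, and it is nonempty by Proposition \ref{prop:exist}.

\begin{proposition}\label{prop:component}
Let $n\ge3$, and suppose that every K-semistable limit of type $\bd$ is a complete intersection of type $\bd$. Then $\calM_\bd=[U_\bd/\PGL_N]$ is a smooth connected component of the K-moduli stack. In particular, $U_\bd$ has a projective good quotient $M_\bd$.
\end{proposition}

\begin{proof}
By the Grothendieck--Lefschetz theorem, the Picard group of a complete intersection of dimension at least three is generated by $\calO(1)$. So isomorphisms between such varieties are linear. Together with the deformation argument at the end of the last proof, this identifies $\calM_\bd$ with an open substack of the K-moduli stack. Smooth varieties are dense in it, so every point of its closure is a limit of type $\bd$. By hypothesis, $\calM_\bd$ is also closed. The last assertion follows from (K4).
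\end{proof}

Not every point of the Grassmannian defines a complete intersection, so we compare with GIT through invariants rather than through one-parameter subgroups.

\begin{proof}[Proof of Theorem \ref{thm:git}]
Write $\Gr=\Gr(c,\Sym^d\C^N)$ and $G=\SL_N$. Then $U=U_\bd$ is a nonempty invariant open subset of $\Gr$. By Theorem \ref{thm:main} and Proposition \ref{prop:component}, it has a good quotient $U\to M$ with $M$ projective.

We claim that $\Gr\setminus U$ has codimension at least two. Suppose that it contains a prime divisor $E$, which is necessarily invariant. Since $\dim\Gr>\dim G$, there is a nonconstant invariant rational function on $\Gr$, and hence an invariant prime divisor $E'\ne E$. As $\Pic\Gr=\mathbb Z$, there is a rational function whose zeros are supported on $E'$ and whose poles are supported on $E$, both being nonempty. It is invariant because $G$ has no nontrivial characters. It is regular on $U$, so it descends to a nonconstant regular function on $M$. This is impossible, and the claim follows.

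In particular $U$ is not affine, so $\dim M>0$. An ample line bundle $\lambda$ on $M$ therefore pulls back to $\calO(k)|_U$ for some $k>0$, with its unique $G$-linearization. By the claim,
\[ H^0(M,\lambda^m)=H^0(U,\calO(km))^G=H^0(\Gr,\calO(km))^G. \]
Let $f$ be a nonzero element of this space, with $m>0$. The open set $U_f$ is affine, being the preimage of $M_f$. Its complement in the smooth affine variety $\Gr_f$ has codimension at least two, so $U_f=\Gr_f$. The sets $U_f$ cover $U$, and the sets $\Gr_f$ cover the semistable locus. Thus $U=\Gr^{ss}$ and $M=\Gr/\!\!/G$.

In both theories, the polystable points are the closed orbits of the semistable locus, and the stable points are the polystable points with finite stabilizer. The remaining assertions follow.
\end{proof}

We finish by checking that degree three is the limit of these results.

\begin{example}\label{ex:sharp}
Let $c=1$, $n\ge3$, and $4\le d\le n+1$. Identify $\C^N$ with the standard representation of the symmetric group $\mathfrak S_{N+1}$, and let $p_2$ and $p_3$ be the power sums of degrees two and three on it. Write $d=2i+3j$ with $i,j\ge0$, and put $F=p_2^ip_3^j$. The stabilizer of $F$ acts irreducibly on $\C^N$, so it lies in no proper parabolic subgroup. By Kempf's theorem \cite{Kem}, $F$ is GIT semistable. However, $i+j\ge2$, so $V(F)$ is not integral, and the conclusion of Theorem \ref{thm:git} fails. The proof of that theorem used the bound on $d$ only through Theorem \ref{thm:main}. Hence some K-semistable limit of hypersurfaces of degree $d$ is not a hypersurface of degree $d$.
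\end{example}

\begin{thebibliography}{DGP24}

\bibitem[AH20]{AH} T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[AGP06]{AGP} C.~Arezzo, A.~Ghigi, and G.~P.~Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. \textbf{591} (2006).

\bibitem[BJ20]{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BHJ17]{BHJ} S.~Boucksom, T.~Hisamoto, and M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem[DLT26]{DLT} K.~DeVleming, J.~Li, and S.~Torres, \emph{Weighted projective degenerations of $\PP^n$}, arXiv:2606.21660.

\bibitem[DGP24]{DGP} S.~Druel, H.~Guenancia, and M.~P\u aun, \emph{A decomposition theorem for $\Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

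\bibitem[Elk78]{Elk} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978).

\bibitem[ESS21]{ESS} D.~Erman, S.~V.~Sam, and A.~Snowden, \emph{Strength and Hartshorne's conjecture in high degree}, Math. Z. \textbf{297} (2021).

\bibitem[Fuj18]{Fuj18} K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. \textbf{140} (2018).

\bibitem[Fuj19]{Fuj19} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

\bibitem[HP24]{HP} A.~H\"oring and T.~Peternell, \emph{Klt degenerations of projective spaces}, arXiv:2403.05250.

\bibitem[Kem78]{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[K+92]{K+} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

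\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LM09]{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Li17]{Li} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017).

\bibitem[Liu22]{Liu} Y.~Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. \textbf{786} (2022).

\bibitem[LX19]{LX} Y.~Liu and C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019).

\bibitem[LXZ22]{LXZ} Y.~Liu, C.~Xu, and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem[LZ22a]{LZhu} Y.~Liu and Z.~Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. \textbf{33} (2022).

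\bibitem[LZ22b]{LZ} Y.~Liu and Z.~Zhuang, \emph{On the sharpness of Tian's criterion for K-stability}, Nagoya Math. J. \textbf{245} (2022).

\bibitem[MM93]{MM} T.~Mabuchi and S.~Mukai, \emph{Stability and Einstein--K\"ahler metric of a quartic del Pezzo surface}, in Einstein metrics and Yang--Mills connections (Sanda, 1990), Dekker, 1993.

\bibitem[OSS16]{OSS} Y.~Odaka, C.~Spotti, and S.~Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. \textbf{102} (2016).

\bibitem[Ope26]{ODP} OpenAI, \emph{The ordinary-double-point gap in every dimension}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[SS17]{SS} C.~Spotti and S.~Sun, \emph{Explicit Gromov--Hausdorff compactifications of moduli spaces of K\"ahler--Einstein Fano manifolds}, Pure Appl. Math. Q. \textbf{13} (2017).

\bibitem[Xu25]{Xu} C.~Xu, \emph{K-stability of Fano varieties}, Cambridge University Press, 2025.

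\bibitem[Zhu21]{Zhuang} Z.~Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021).

\end{thebibliography}

\end{document}
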